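\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal regularity of the body map]{Optimal regularity of the body map at a strict type-II blowup of harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the outer energy scale at a finite-time singularity of 2D harmonic map flow is $O\big((T-t)^{\frac{1+\alpha}{2}}\big)$. We prove that the body map has modulus of continuity $r^\alpha\sqrt{\log(1/r)}$ if $0<\alpha<1$, and $r\log(1/r)$ if $\alpha=1$. We construct examples attaining these moduli for every $\alpha$. For compact homogeneous targets, we prove Topping's conjecture that the body map is continuous, with no assumption on the rate or on the number of bubbles.
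\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Let $M$ be a Riemannian surface and $N$ a closed Riemannian manifold. The harmonic map flow of Eells and Sampson \cite{ES} is the equation
\begin{equation}\label{hm}
\frac{\p u}{\p t}=\mathcal T(u),
\end{equation}
where the tension field $\mathcal T(u)$ is the negative gradient of the energy $\frac12\int_M|du|^2\,dV$. Throughout the paper, $u$ is a smooth solution on $M\times[0,T)$ with bounded energy, and $T<\infty$. By the work of Struwe \cite{St85}, $u$ extends smoothly to time $T$ away from finitely many points, at which bubbles form. The limit $u(T)$ is called the \emph{body map}.

Topping \cite{TopW} found a smooth target for which the body map can be discontinuous, and conjectured that this cannot happen when $N$ is real-analytic. Continuity is known if the energy is H\"older continuous in time \cite{TopH}, and for almost-holomorphic flows into K\"ahler targets of nonnegative bisectional curvature \cite{SW}. In the latter case, He, Li, and Song \cite{HLS} have shown that $u(T)\in W^{2,2}$. Using {\L}ojasiewicz inequalities, Waldron \cite{WalL} proved the conjecture for the round target $S^2$, and Rupflin, Waldron, and Woodward \cite{RWW} proved it at points where only one bubble forms.

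For a general smooth target, the regularity of $u(T)$ is tied to the outer energy scale $\lambda(t)$, whose definition is recalled in \S\ref{sec:main}. Waldron \cite{Wal} calls a singularity \emph{strictly type-II} if
\begin{equation}\label{strict}
\lambda(t)=O\big((T-t)^{\frac{1+\alpha}{2}}\big)
\end{equation}
for some $0<\alpha\le1$, and proves that the body map is then $C^{\alpha/3}$. We determine the optimal conclusion. For small $r>0$, put
\[
\omega_\alpha(r)=\begin{cases} r^\alpha\sqrt{\log(1/r)} & (0<\alpha<1),\\ r\log(1/r) & (\alpha=1).\end{cases}
\]

\begin{thm}\label{thm:upper}
If \eqref{strict} holds at $x_0$, then
\[
\dist\big(u(x,T),u(x',T)\big)\le C\,\omega_\alpha\big(\dist(x,x')\big)
\]
for all $x,x'$ near $x_0$. In particular, the body map is $C^\beta$ near $x_0$ for every $\beta<\alpha$.
\end{thm}

\begin{thm}\label{thm:sharp}
For every $0<\alpha\le1$, there are smooth metrics on $M=S^2$ and $N=S^4\times S^1$, and a solution of \eqref{hm} with a singularity at $(x_0,T)$, such that $\lambda(t)\asymp(T-t)^{\frac{1+\alpha}{2}}$ and
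\[
\dist\big(u(x,T),u(x_0,T)\big)\ge c\,\omega_\alpha\big(\dist(x,x_0)\big)
\]
for all $x$ near $x_0$, where $c>0$. In particular, the body map is not $C^{0,\alpha}$.
\end{thm}

Theorem \ref{thm:upper} is deduced from Theorem \ref{thm:main}, whose first part applies to every finite-time singularity. Corollary \ref{cor} also gives continuity under a Dini condition much weaker than \eqref{strict}, and a Lipschitz bound for rates that include the rate $(T-t)/|\log(T-t)|^2$ of Rapha\"el and Schweyer \cite{RS}.

For a large class of targets, no hypothesis on the rate is needed.

\begin{thm}\label{thm:hom}
If the isometry group of $N$ acts transitively, then the body map is continuous. More precisely, for each $x_0\in M$, the map $u(x,t)$ has a limit as $(x,t)\to(x_0,T)$ within the region $\dist(x,x_0)^2\ge T-t$.
\end{thm}

This proves Topping's conjecture on continuity, with arbitrary bubble trees, for all round spheres and, more generally, all compact symmetric spaces and compact Lie groups with left-invariant metrics. We do not settle the conjecture for general real-analytic targets. The metrics in Theorem \ref{thm:sharp} are not analytic.

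The proof of Theorem \ref{thm:upper} is a blowup argument in the style of Simon \cite{Sim}, applied to the weighted energy $\int|x|^2|du|^2$. A Gaussian version of this quantity was used in \cite{WalL}. An estimate for the Cauchy transform shows that the bubbles contribute at most $C\lambda^2\log(\sqrt{T-t}/\lambda)$ to it. If the weighted energy is much larger than this, the normalized maps converge to a solution of the linear heat equation with a possible logarithmic singularity. As in \cite{Wal}, the stress-energy tensor controls this radial term. Here we use it to differentiate the weighted energy in time, which produces a dissipation term of favorable sign and avoids any loss in the exponent.

For Theorem \ref{thm:sharp}, we first write down the map and then adjust the target metric to make it a solution. Theorem \ref{thm:hom} uses no {\L}ojasiewicz inequality. The conservation laws given by Killing fields, familiar from H\'elein's regularity theory \cite{Hel}, bound the speed of the Gaussian mean of $u$ by the dissipation in Struwe's monotonicity formula \cite{St88}.

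\section{Technical results}

Fix $x_0\in M$, embed $N$ isometrically in $\R^K$, and shift time so that $T=0$. Choose conformal coordinates centered at $x_0$ in which the metric is $\xi^2|dx|^2$, with $\xi(0)=1$ and $d\xi(0)=0$. Write $D_r$ for the coordinate disk and $P_r=D_r\times(-r^2,0)$. After a parabolic rescaling, $u$ is smooth on $\overline{P_4}\setminus\{(0,0)\}$ and
\[
|\xi-1|+|x||\n\xi|\le10^{-3}|x|^2.
\]
Norms and integrals will be Euclidean, and constants may depend on $u$ unless we say otherwise. The flow becomes
\begin{equation}\label{flow}
\xi^2u_t=\tau(u):=\Delta u+A(u)(\n u,\n u),
\end{equation}
where $A$ is the second fundamental form, with the appropriate sign. The local energy inequality gives $u_t\in L^2(P_4)$.

We use $\eps$-regularity in the following form (\cite{St85}, \cite[Theorem 3.4]{SW}). There is $\eps_0>0$, depending on $N$, such that
\begin{equation}\label{epsreg}
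\sup_{[t-\rho^2,t]}\int_{D_\rho(x)}|\n u|^2\le\eta\le\eps_0\quad\Longrightarrow\quad\rho^2|\n u(x,t)|^2\le C_N\eta.
\end{equation}

The stress-energy tensor $S_{ij}=\p_iu\cdot\p_ju-\frac12\delta_{ij}|\n u|^2$ is trace-free, and $\p_iS_{ij}=\tau(u)\cdot\p_ju$. Hence, for compactly supported $\phi(x)$,
\begin{equation}\label{virial}
\frac{d}{dt}\int\tfrac12\phi|\n u|^2+\int\phi\,\xi^2|u_t|^2=-\int u_t\cdot\p_ju\;\p_j\phi=\int S_{ij}\,\p_i(\xi^{-2}\p_j\phi).
\end{equation}
Fix a radial cutoff $0\le\chi\le1$, equal to one on $D_1$ and supported in $D_2$. Define
\[
\phi_r=|x|^2\chi(x/r),\qquad\Psi(r)=\Big(r^{-4}\int_{P_r}|x|^2|\n u|^2\Big)^{1/2}.
\]

\begin{lemma}\label{lem:cacc}
For $0<r\le1$, we have
\begin{equation}\label{cacc}
\sup_{-r^2\le t<0}\int_{D_r}|x|^2|\n u|^2+\int_{P_r}|x|^2|u_t|^2\le Cr^2\Psi(2r)^2.
\end{equation}
Moreover, $\Psi(r)\to0$ as $r\to0$, and for small $x\ne0$,
\begin{equation}\label{pointwise}
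|x||\n u(x,t)|\le C\Psi(4|x|)\qquad(-|x|^2\le t\le0).
\end{equation}
\end{lemma}

\begin{proof}
Take $\phi=\phi_r$ in \eqref{virial}. Since $S$ is trace-free and $\n^2\phi_r=2I$ on $D_r$, the last integral is bounded by $Cr^{-2}\int_{D_{2r}}|x|^2|\n u|^2$. Integrating in time, and averaging over the initial time in $(-4r^2,-r^2)$, gives \eqref{cacc}.

By the first equality in \eqref{virial} and the energy bound, the oscillation of $r^{-2}\int\phi_r|\n u|^2$ over $-r^2<t<0$ is at most $C(\delta+\delta^2)$, where $\delta=\|u_t\|_{L^2(P_{2r})}$. Since $\phi_r(0)=0$, the limit of this quantity as $t\nearrow0$ is
\[
r^{-2}\int\phi_r|\n u(0)|^2\le4\int_{D_{2r}}|\n u(0)|^2.
\]
Both bounds tend to zero with $r$, so $\Psi(r)\to0$. Now \eqref{pointwise} follows from \eqref{epsreg} and \eqref{cacc}, with $\rho=|x|/2$ and $r=2|x|$.
\end{proof}

Hardy's inequality $\int_0^1f^2r\,dr\le\int_0^1(f')^2r^3\,dr$ holds whenever $f(1)=0$. Together with the Poincar\'e inequality on an annulus, it gives
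\begin{equation}\label{hardy}
\int_{D_r}|f-\bar f|^2\le C\int_{D_r}|x|^2|\n f|^2
\end{equation}
for $f$ smooth away from the origin, where $\bar f$ is the mean over $D_r\setminus D_{r/2}$. If $f$ also depends on time and $c_r$ is the mean of $\bar f$ over $(-r^2,0)$, it follows that
\begin{equation}\label{hardy2}
\int_{P_r}|f-c_r|^2\le C\int_{P_r}|x|^2\big(|\n f|^2+r^2|f_t|^2\big).
\end{equation}

The next lemma is the neck estimate, and concerns a single map. Let
\[
\Theta(a)=a\sqrt{\log(e+1/a)},\qquad\Theta(0)=0.
\]
This function is increasing and $\Theta(a)/a$ is decreasing. In particular, $\Theta$ is subadditive and $\Theta(La)\le L\Theta(a)$ for $L\ge1$.

\begin{lemma}\label{lem:neck}
There is $0<\eps_1\le1$, depending only on $N$, as follows. Let $w:\overline{D_2}\to N$ be smooth, with $\int|\n w|^2\le E$, and suppose that $|x||\n w|\le\eps_1$ for $\ell\le|x|\le2$, where $0\le\ell\le1$. Put
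\[
H^2=\int_{D_2}|x|^2\big(|\n w|^2+|\tau(w)|^2\big).
\]
Then, for $0<\kappa\le1$ and $C=C(N,E)$,
\begin{align}
\int_{D_1}|x||\n w|^2&\le C(\ell+H^2),\label{neck1}\\
\int_{D_\kappa}|x|^2|\n w|^2&\le C\big(\Theta(\ell+H^2)^2+\kappa^{4/3}H^2\big).\label{neck2}
\end{align}
\end{lemma}

\begin{proof}
Let $z=x^1+ix^2$ and $F=z\p_zw$, so that $|F|=\frac12|x||\n w|$ and
\[
4\p_{\bar z}F=z\tau(w)-zA(\n w,\n w).
\]
Denote the left side of \eqref{neck1} by $m$. Write $\chi F=\frac1{\pi z}*\p_{\bar z}(\chi F)=F_1+F_2$, where $F_1$ is the contribution of $-\frac14zA(\n w,\n w)\mathbf 1_{D_1}$. This source has $L^1$-norm at most $C_Nm$. Since $1/z$ belongs to weak $L^2$,
\begin{equation}\label{weak}
|\{|F_1|>h\}|\le C_Nm^2/h^2\qquad(h>0).
\end{equation}
The source of $F_2$ is supported in $D_2$. It is bounded by $C|x|(|\tau(w)|+|\n w|)$, because $|\n w|\le1$ on $D_2\setminus D_1$. Young's inequality gives $\|F_2\|_{L^6(D_1)}\le CH$.

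On $D_1\setminus D_\ell$ we have $|F|\le\min(|F_1|,\eps_1)+|F_2|$. For any set $\Omega$ we have $\int_\Omega|x|^{-1}\le C|\Omega|^{1/2}$, so \eqref{weak} gives
\[
\int\frac{\min(|F_1|,\eps_1)^2}{|x|}\le C_N\int_0^{\eps_1}h\cdot\frac mh\,dh=C_N\eps_1m.
\]
Also $\int_{D_1}|F_2|^2/|x|\le CH^2$ by H\"older's inequality. Thus $m\le\ell E+C_N\eps_1m+CH^2$, which proves \eqref{neck1} if $\eps_1$ is small. Similarly,
\[
\int_{D_1}\min(|F_1|,\eps_1)^2\le\int_0^12h\min(\pi,C_Nm^2/h^2)\,dh\le C\Theta(m)^2.
\]
We have $\int_{D_\kappa}|F_2|^2\le C\kappa^{4/3}H^2$ and $\int_{D_\ell}|x|^2|\n w|^2\le\ell^2E$. Adding these bounds and using \eqref{neck1} gives \eqref{neck2}.
\end{proof}

The last lemma of this section excludes logarithmic singularities from blowup limits.

\begin{lemma}\label{lem:remove}
Let $v$ be an $\R^K$-valued solution of the heat equation on $(\R^2\setminus\{0\})\times(-\infty,0)$, with $|x|\n v$ and $|x|v_t$ in $L^2_{\rm loc}(\R^2\times(-\infty,0))$. Suppose that for every $\kappa>0$,
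\begin{equation}\label{virialineq}
\frac d{dt}\int\tfrac12\phi_\kappa|\n v|^2\le\int S_{ij}(v)\,\p_i\p_j\phi_\kappa
\end{equation}
in the sense of distributions. Then $v$ extends to a smooth solution on $\R^2\times(-\infty,0)$.
\end{lemma}

\begin{proof}
Let $F=z\p_zv=\frac12(rv_r-iv_\theta)$. For almost every $t$, the two sides of $4\p_{\bar z}F=zv_t$ belong to $H^{-1}_{\rm loc}(\R^2)$ and agree away from the origin. No nonzero distribution supported at a point belongs to $H^{-1}(\R^2)$, so they agree everywhere. Hence $F\in L^2_tH^1_x$ locally.

Let $c_\kappa(t)$ be the mean of $F$ over $D_{2\kappa}$. It is real, since $v_\theta$ has mean zero on circles. With $\psi=r^{-1}\p_r\phi_\kappa$, we have
\[
S_{ij}(v)\,\p_i\p_j\phi_\kappa=2\,\frac{\psi'}r\,\mathrm{Re}(F\cdot F),\qquad\int\frac{\psi'}r\,dx=-4\pi,\qquad\Big|\frac{\psi'}r\Big|\le\frac C{\kappa^2},
\]
where the dot product is complex bilinear. Expanding around $c_\kappa$ and using the Poincar\'e inequality, we obtain
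\[
\int S_{ij}(v)\,\p_i\p_j\phi_\kappa\le-4\pi|c_\kappa|^2+C\int_{D_{2\kappa}}|\n F|^2.
\]
Testing \eqref{virialineq} against $0\le\eta\in C_c^\infty(-\infty,0)$ gives
\[
4\pi\int\eta|c_\kappa|^2\,dt\le\iint\tfrac12\eta'\phi_\kappa|\n v|^2+C\int\!\!\int_{D_{2\kappa}}\eta|\n F|^2\longrightarrow0\qquad(\kappa\to0).
\]
By the Poincar\'e inequality again, $\kappa^{-2}\int\!\int_{D_{2\kappa}}\eta|F|^2\to0$. Therefore
\[
\iint\eta\,|\n v|\,|\n(\chi(x/\kappa))|\to0.
\]
We have $v\in L^2_{\rm loc}$ by \eqref{hardy}, and $|\n v|=2|F|/|x|\in L^1_{\rm loc}$ by Sobolev embedding. Multiplying any test function by $1-\chi(x/\kappa)$ and letting $\kappa\to0$, we conclude that $v$ solves the heat equation weakly across $x=0$.
\end{proof}

\section{Main Theorem}\label{sec:main}

\begin{defn}[{\cite[Definition 4.2]{SW}}]
Let $B_\rho$ be the geodesic ball about $x_0$. Given $\eps,R>0$, the \emph{outer energy scale} is
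\[
\lambda(t)=\inf\Big\{\lambda\in[0,R]:\ \sup_{\lambda<\rho<R}\int_{B_\rho\setminus B_{\rho/2}}|du(t)|^2\,dV<\eps\Big\}.
\]
\end{defn}

We fix $0<\eps<\eps_0$, where $\eps_0$ is decreased so that $C_N\eps_0\le(\eps_1/8)^2$ in \eqref{epsreg}. We may assume that the rescaling of the previous section makes $D_4\subset B_R$. For $0<r\le1$, put
\[
\Lambda(r)=\sup_{-r^2\le t<0}\lambda(t).
\]
Then \eqref{strict} says that $\Lambda(r)=O(r^{1+\alpha})$.

Let $0<r\le\frac12$ and $-r^2<t<0$. If $\Lambda(2r)\le|x|\le2r$, then \eqref{epsreg} applies on $D_{|x|/8}(x)$ and gives $|x||\n u(x,t)|\le\eps_1$. So, provided $\Lambda(2r)\le r$, Lemma \ref{lem:neck} applies to $w(x)=u(rx,t)$. By \eqref{flow} and \eqref{cacc}, its parameters satisfy
\begin{equation}\label{params}
\ell=\frac{\Lambda(2r)}r,\qquad r^{-2}\int_{-r^2}^0H(t)^2\,dt\le C\Psi(4r)^2.
\end{equation}

For the endpoint $\alpha=1$, we need to keep track of the linear part of $u$. Let $G(x,\sigma)=(4\pi\sigma)^{-1}e^{-|x|^2/4\sigma}$, and define
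\[
b(r)=\int\chi(4x)\,u(x,-r^2)\otimes\frac x{2r^2}\,G(x,r^2)\,dx.
\]

\begin{lemma}\label{lem:b}
With the sum taken over dyadic $\rho\in[r,\frac14]$, we have
\[
|b(r)|\le C+C\sum_\rho\Big(\frac{\Lambda(2\rho)}{\rho^2}+\frac{\Psi(4\rho)^2}\rho\Big).
\]
\end{lemma}

\begin{proof}
The kernel $\frac x{2|t|}G(x,|t|)$ solves the backward heat equation and is bounded by $C|x|(|x|^2+|t|)^{-2}$. The function $(\p_t-\Delta)(\chi(4x)u)$ is bounded outside $D_{1/4}$. Inside $D_{1/4}$, it is bounded by $C|\n u|^2+C|x|^2|u_t|$. Integrating their product over $-1<t<-r^2$ gives
\[
|b(r)|\le C+C\sum_\rho\rho^{-4}\int_{P_\rho}\big(|x||\n u|^2+|x|^3|u_t|\big).
\]
The second integrand contributes $O(\rho)$ to each term, since $u_t\in L^2$. By \eqref{neck1} and \eqref{params},
\[
\int_{P_\rho}|x||\n u|^2\le C\rho^2\Lambda(2\rho)+C\rho^3\Psi(4\rho)^2.
\]
(If $\Lambda(2\rho)>\rho$, this follows directly from the energy bound.)
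\end{proof}

\begin{prop}\label{prop:blowup}
Let $0<\gamma<2$, and let $\omega>0$ be continuous on $(0,1]$, with $r^{-\gamma}\omega(r)$ nonincreasing and
\[
\Theta(\Lambda(r)/r)=O(\omega(r)).
\]
If $\gamma\ge1$, assume also that $r|b(r)|=O(\omega(r))$. Then $\Psi(r)=O(\omega(r))$.
\end{prop}

\begin{proof}
Suppose not. Then there are $r_j\to0$ with
\[
\frac{\Psi(r_j)}{\omega(r_j)}=\max_{[r_j,1]}\frac\Psi\omega\longrightarrow\infty.
\]
Put $\delta_j=\Psi(r_j)$, which tends to zero by Lemma \ref{lem:cacc}. For $1\le L\le1/r_j$ we have $\Psi(Lr_j)\le L^\gamma\delta_j$. For fixed $L\ge1$ we have
\begin{equation}\label{negligible}
\Theta\big(\Lambda(Lr_j)/r_j\big)=o(\delta_j).
\end{equation}
Let
\[
v_j(x,t)=\delta_j^{-1}\big(u(r_jx,r_j^2t)-p_j\big),
\]
where $p_j\in\R^K$ is chosen so that $v_j$ has mean zero on $(D_1\setminus D_{1/2})\times(-1,0)$. Then $\int_{P_1}|x|^2|\n v_j|^2=1$. For $1\le L\le1/(2r_j)$, \eqref{cacc} gives
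\begin{equation}\label{vbounds}
\sup_{-L^2\le t<0}\int_{D_L}|x|^2|\n v_j|^2+\int_{P_L}|x|^2|\p_tv_j|^2\le CL^{2+2\gamma}.
\end{equation}
By \eqref{hardy2}, the means $c_L$ of $v_j$ at consecutive dyadic scales differ by at most $CL^\gamma$. Hence, in the same range of $L$,
\begin{equation}\label{growth}
\int_{P_L}|v_j|^2\le CL^{4+2\gamma}.
\end{equation}

By \eqref{vbounds} and \eqref{epsreg}, $\n v_j$ is locally bounded away from $x=0$. There, the right side of
\[
\xi(r_jx)^2\p_tv_j-\Delta v_j=\delta_jA(\n v_j,\n v_j)
\]
tends to zero. By interior parabolic estimates, a subsequence of $v_j$ converges to a solution $v$ of the heat equation. The convergence of $v_j$ and $\n v_j$ is locally uniform on $(\R^2\setminus\{0\})\times(-\infty,0)$, and $v$ inherits \eqref{vbounds} and \eqref{growth}.

We claim that $|x|\n v_j\to|x|\n v$ strongly in $L^2(P_L)$ for each $L\ge1$. Times near $t=0$ are controlled by \eqref{vbounds}, so it suffices to exclude concentration at $x=0$. Apply Lemma \ref{lem:neck} at the scale $r=Lr_j$. By \eqref{params}, for any $n\ge1$ we have $H^2\le n\delta_j^2$ outside a set of rescaled times of measure at most $C_L/n$. By \eqref{negligible}, $\Theta(\ell+n\delta_j^2)=o(\delta_j)$. We use \eqref{vbounds} on the exceptional set and \eqref{neck2} on its complement, to obtain
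\[
\limsup_{j\to\infty}\int_{-L^2}^0\int_{D_{\kappa L}}|x|^2|\n v_j|^2\le C_L\big(n^{-1}+n\kappa^{4/3}\big).
\]
Letting $\kappa\to0$ and then $n\to\infty$ proves the claim. In particular,
\begin{equation}\label{nontrivial}
\int_{P_1}|x|^2|\n v|^2=1.
\end{equation}

Now rescale \eqref{virial}, take $\phi=\phi_\kappa$, and discard the nonnegative term involving $|\p_tv_j|^2$. The trace-free part of $\n(\xi(r_jx)^{-2}\n\phi_\kappa)$ is $|x|^2$ times a bounded, uniformly convergent tensor. By the claim we may pass to the limit, which gives \eqref{virialineq}. Lemma \ref{lem:remove} shows that $v$ solves the heat equation on all of $\R^2\times(-\infty,0)$.

By \eqref{growth} and interior estimates, on $P_{L/2}$ we have
\[
|\n v|\le CL^{\gamma-1},\qquad|\n^2v|\le CL^{\gamma-2}.
\]
Letting $L\to\infty$, we see that $v$ is an affine function of $x$, independent of $t$. If $\gamma<1$ it is constant, contrary to \eqref{nontrivial}.

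If $\gamma\ge1$, we use the identity
\[
\frac{r_j}{\delta_j}\int_1^2b(r_j\sqrt\sigma)\,d\sigma=\int_1^2\!\!\int\chi(4r_jx)\,v_j(x,-\sigma)\otimes\frac x{2\sigma}\,G(x,\sigma)\,dx\,d\sigma,
\]
in which $p_j$ has dropped out because the kernel is odd. The left side tends to zero by hypothesis. The right side tends to the constant $\n v$, by weak convergence in $L^2_{\rm loc}$ and \eqref{growth}. This again contradicts \eqref{nontrivial}.
\end{proof}

\begin{thm}\label{thm:main}
The following estimates hold for small $r=|x|>0$ and $-r^2\le t\le0$.
\begin{enumerate}
\item[(a)] For every $0<\gamma<1$,
\begin{equation}\label{mainest}
r|\n u(x,t)|\le C_\gamma\,r^\gamma\Big(1+\int_r^1\Theta\Big(\frac{\Lambda(\rho)}\rho\Big)\frac{d\rho}{\rho^{1+\gamma}}\Big).
\end{equation}
\item[(b)] If $\Lambda(\rho)=O(\rho^2)$, then $|\n u(x,t)|\le C\log(1/r)$.
\item[(c)] If $\Lambda(\rho)=O(\rho^2|\log\rho|^{-q})$ as $\rho\to0$, for some $q>1$, then $|\n u(x,t)|\le C$.
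\end{enumerate}
\end{thm}

\begin{proof}
(a) Let $\omega(r)$ be the right side of \eqref{mainest} without the constant. Then $r^{-\gamma}\omega$ is nonincreasing. Since $\Lambda$ is nondecreasing, the part of the integral over $[r,2r]$ shows that $\Theta(\Lambda(r)/r)=O(\omega(r))$. Proposition \ref{prop:blowup} gives $\Psi=O(\omega)$, and \eqref{pointwise} gives \eqref{mainest}.

(b), (c) The proof of (a), with $\gamma=\frac34$, gives $\Psi(r)=O(r^{3/4})$. Hence the terms involving $\Psi$ in Lemma \ref{lem:b} have a bounded sum. We get $|b(r)|\le C\log(e/r)$ in case (b), and $|b(r)|\le C$ in case (c). Now apply Proposition \ref{prop:blowup} with $\gamma=1$ and with $\omega(r)=r\log(e/r)$ or $\omega(r)=r$, respectively, and use \eqref{pointwise}.
\end{proof}

\begin{cor}[Cf.\ Theorem \ref{thm:upper}]\label{cor}
Let $u$ be a smooth solution of \eqref{hm} on $M\times[0,T)$ with bounded energy, and let $\lambda(t)$ be its outer energy scale at $x_0$, with $0<\eps<\eps_0$.
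\begin{enumerate}
\item[(a)] If \eqref{strict} holds, then $u(T)$ has modulus of continuity $C\omega_\alpha$ near $x_0$.
\item[(b)] If $\lambda(t)=O\big((T-t)|\log(T-t)|^{-q}\big)$ with $q>1$, then $u(T)$ is Lipschitz near $x_0$.
\item[(c)] If $\int_0^1\Theta(\Lambda(r)/r)\,dr/r<\infty$, then $u(T)$ is continuous at $x_0$. This holds, for example, if $\lambda(t)=O\big(\sqrt{T-t}\,|\log(T-t)|^{-q}\big)$ with $q>1$.
\end{enumerate}
\end{cor}

\begin{proof}
In case (c), Fubini's theorem shows that the right side $\omega$ of \eqref{mainest} is integrable against $dr/r$. Also $\omega(r)\le C\int_{r/2}^r\omega\,d\rho/\rho\to0$. Integrating \eqref{mainest} along rays and circles shows that the body map has a limit at $x_0$. Part (b) is immediate from Theorem \ref{thm:main}(c).

For (a), use Theorem \ref{thm:main}(a) with $\alpha<\gamma<1$, or Theorem \ref{thm:main}(b) if $\alpha=1$. This gives $|x||\n u(x,0)|\le C\omega_\alpha(|x|)$. Let $|x'|\le|x|$. If $|x-x'|\le|x|/2$, integrate along the segment from $x$ to $x'$ and use that $\omega_\alpha(r)/r$ is decreasing. Otherwise, join both points to the origin and use $\int_0^r\omega_\alpha\,d\rho/\rho\le C\omega_\alpha(r)$.
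\end{proof}

\section{Homogeneous targets}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
We keep the notation of \S2, and first extend $u$ to the plane. Let $\beta(r)$ be smooth and nondecreasing, equal to $r$ for $r\le\frac12$ and constant for $r\ge1$, with $\beta\le1$. Put $w(x,t)=u(\beta(|x|)x/|x|,t)$ for $-1\le t<0$. The derivatives of $w$ are bounded on $\{|x|\ge\frac12\}$, and
\[
w_t=\tau(w)+f,
\]
where $f$ is tangent to $N$, $|f|\le C|x|^2|u_t|$ on $D_{1/2}$, and $|f|\le C$ elsewhere.

Let $\sigma=-t$ and $G=G(x,\sigma)$, and write $\|\cdot\|$ for the norm of $L^2(G\,dx)$. Since $|x|^4G\le C$ on $D_{1/2}$, we have $\int_{-1}^0\|f\|^2\,dt<\infty$. Let
\[
\hat\tau=\tau(w)-\frac{x\cdot\n w}{2\sigma},\qquad m(t)=\int wG\,dx.
\]
Thus $\hat\tau$ is the tangential part of $G^{-1}\mathrm{div}(G\n w)$. Differentiating in time with $x/\sqrt\sigma$ held fixed, we find
\begin{equation}\label{struwe}
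\frac d{dt}\Big(\frac\sigma2\|\n w\|^2\Big)=-\sigma\int\hat\tau\cdot(\hat\tau+f)\,G,\qquad m'=\int(\hat\tau+f)\,G.
\end{equation}
The first identity is Struwe's monotonicity formula \cite{St88}, and it implies
\begin{equation}\label{dissipation}
\int_{-1}^0\sigma\|\hat\tau\|^2\,dt<\infty.
\end{equation}
Integrating $\p_i(x^jS_{ij})=\tau(w)\cdot(x\cdot\n w)$ against $G$ gives
\[
\int\hat\tau\cdot(x\cdot\n w)\,G=-\frac1{4\sigma}\big\||x|\n w\big\|^2.
\]
This yields Waldron's weighted Poincar\'e inequality \cite[Lemma 2.1]{WalL}:
\begin{equation}\label{wald}
\big\||x|\n w\big\|\le4\sigma\|\hat\tau\|.
\end{equation}

We also need the inequality
\begin{equation}\label{gausshardy}
\Big\|h-\int hG\Big\|\le C\big\||x|\n h\big\|
\end{equation}
for smooth bounded $h$. To prove it, scale to $\sigma=1$ and subtract from $h$ its mean over $D_2\setminus D_1$. By \eqref{hardy}, $\|h\|_{L^2(D_2)}\le C\||x|\n h\|$. The function $(1-\chi)h$ vanishes on $D_1$, and its gradient has norm at most $C\||x|\n h\|$. The Gaussian Poincar\'e inequality then gives the same bound on $\|(1-\chi)h\|$, and \eqref{gausshardy} follows.

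Since $N$ is homogeneous, there are Killing fields $X_1,\dots,X_n$ spanning every tangent space. The bundle map $V\mapsto(V\cdot X_k)_k$ is injective, so there are smooth maps $Z_k:N\to\R^K$ with
\[
V=\sum_k\big(V\cdot X_k(p)\big)Z_k(p)\qquad(V\in T_pN).
\]
Because the covariant derivative of $X_k$ is skew-symmetric,
\[
\int\hat\tau\cdot X_k(w)\,G=-\sum_i\int\p_iw\cdot\n^N_{\p_iw}X_k\;G=0.
\]
We may therefore subtract from $Z_k(w)$ its Gaussian mean $\bar Z_k$, and write
\[
\int\hat\tau\,G=\sum_k\int\big(\hat\tau\cdot X_k(w)\big)\big(Z_k(w)-\bar Z_k\big)\,G.
\]
By \eqref{gausshardy} and \eqref{wald}, the right side is bounded by $C\sigma\|\hat\tau\|^2$. Hence
\[
|m'|\le C\sigma\|\hat\tau\|^2+\|f\|,
\]
which is integrable by \eqref{dissipation}. So $m(t)$ converges to some $p_0\in\R^K$ as $t\nearrow0$.

By \eqref{dissipation}--\eqref{gausshardy}, we also have $\int_{-1}^0\|w-m\|^2\,dt/\sigma<\infty$. For each small $r$ we can thus choose $t_r\in(-r^2,-r^2/2)$ so that $\|w(t_r)-p_0\|\to0$ as $r\to0$. On the annulus $U_r=D_{2r}\setminus D_r$, this gives $r^{-2}\int_{U_r}|u(t_r)-p_0|^2\to0$. For $-r^2\le t\le0$, \eqref{cacc} gives
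\[
r^{-2}\int_{U_r}|u(t)-u(t_r)|^2\le C\Psi(4r)^2\to0.
\]
By \eqref{pointwise}, the oscillation of $u(t)$ on $U_r$ also tends to zero, uniformly for these times. Hence $u(t)\to p_0$ uniformly on $U_r$ for $-r^2\le t\le0$. Taking $r=\frac23|x|$ or replacing $r$ by any fixed multiple does not affect the argument, and the theorem follows.
\end{proof}

\section{Sharpness}

We now prove Theorem \ref{thm:sharp}. Topping's example \cite{TopW} also relies on a perturbation of the target that vanishes to infinite order. The device of choosing the target metric after the map is used for stationary harmonic maps in \cite{JLY}, and heat potentials describe the tail of a shrinking bubble in \cite{DDW}. In our construction, the bubble turns slowly in the target, and its angle records the time. Errors of size $(T-t)^\delta$ vanish to infinite order in this angle, so they can be absorbed into a smooth metric.

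\subsection{Notation}
Let $M=S^2$ carry a rotationally symmetric metric that is flat on the unit disk $D_1$ about the pole $x_0$, with polar coordinates $(r,\theta)$. Again $T=0$, and we set
\[
\sigma=-t,\quad\mu=\sigma^{\frac{1+\alpha}2},\quad\varrho=\frac r\mu,\quad\zeta=\frac1{\log(1/\sigma)},\quad\nu=(\cos\zeta,\sin\zeta)\in\R^2\subset\C^2.
\]
On $N=(\C^2\cup\{\infty\})\times\R/\mathbb Z$, with coordinates $(p,y)$, take the metric
\[
h_0=\varphi(|p|)^2|dp|^2+dy^2,
\]
where $\varphi>0$ is smooth, $\varphi(s)=1$ for $s\le\frac12$, and $\varphi(s)=s^{-2}$ for $s\ge2$. This metric is Euclidean in $(p,y)$ for $|p|\le\frac12$. With $q=p/|p|^2$, it is Euclidean in $(q,y)$ for $|q|\le\frac12$. At each fixed time, the \emph{model map} $(\varrho^{-1}e^{i\theta}\nu,0)$ is a conformal parametrization of a totally geodesic sphere, so it is harmonic.

We say that a function of $(\varrho,\sigma)$, defined for $\frac18\le\varrho\le8$ and small $\sigma$, belongs to $\cS^m$ if
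\[
\p_\varrho^i(\sigma\p_\sigma)^jf=O(\sigma^{m'})\qquad\text{for all }i,j\ge0\text{ and all }m'<m.
\]
The same notation is used for functions of $t$ alone, and for $e^{i\theta}$ times such functions. The operators $r\p_r$ and $\sigma\p_t$ preserve $\cS^m$, and $r^2\in\cS^{1+\alpha}$. Since $\p_\zeta=\zeta^{-2}\sigma\p_\sigma$, a function in $\cS^m$ with $m>0$ extends by zero to a \emph{smooth} function of $(\varrho,\zeta)$ across $\zeta=0$.

For $f$ smooth on $(-\infty,0)$ and vanishing for $t\le-1$, let
\[
\cH f(r,t)=\int_0^\infty e^{-r^2/4s}f(t-s)\,\frac{ds}{2s}.
\]
Both $\cH f$ and $e^{i\theta}\p_r\cH f$ solve the heat equation for $r>0$. We have $\p_t\cH f=\cH f'$, and $r\p_r\cH f\to-f$ as $r\to0$. Hence
\begin{equation}\label{flux}
r\p_r\cH f+f=\int_0^r\cH f'(r',t)\,r'\,dr'.
\end{equation}
For $r\le1$ we have $|(r\p_r)^i\cH f|\le C_i\log(2/r)\sup_{t'\le t}|f(t')|$. Applying this to the time derivatives of $f$, and using \eqref{flux}, we obtain
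\begin{equation}\label{Hest}
f\in\cS^m,\ m\le1\quad\Longrightarrow\quad\cH f'\in\cS^{m-1},\quad r\p_r\cH f+f\in\cS^{m+\alpha}.
\end{equation}

If $f$ is bounded, these two potentials are smooth up to $t=0$ away from $r=0$. We transplant them to $M$ by multiplying by $\chi(2x)$ and removing the resulting error with a solution of the inhomogeneous linear heat equation on $M$, with zero initial data. This gives solutions on $M\setminus\{x_0\}$ with the same symmetry. On $D_{1/2}$, they differ from the potentials by functions that are smooth up to $t=0$. These corrections are $O(r)$ in the equivariant case, and have $r\p_r=O(r^2)$ in the radial case.

Finally, we record the tangential part of the equation. Let $h$ be a metric on $N$, and let $u$ be a map whose spacetime pullback has the form
\begin{equation}\label{kform}
u^*h=(k^++k^-)\frac{dr^2}{r^2}+(k^+-k^-)\,d\theta^2+2j\,\frac{dr}r\,dt+k^0dt^2,
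\end{equation}
with coefficients independent of $\theta$. Put $W=\tau_h(u)-u_t$. The stress-energy and pointwise energy identities give $h(W,u_\theta)=0$ and
\begin{equation}\label{E12}
\begin{split}
E_1&:=r^3h(W,u_r)=r\p_rk^--r^2j,\\
E_2&:=r^2h(W,u_t)=r\p_rj-\p_tk^+-r^2k^0.
\end{split}
\end{equation}
If $v(r,t)\in\R^2$ and $u=(e^{i\theta}v,y(r,t))$, then $u^*h_0$ has the form \eqref{kform}.

\subsection{The sphere component}
Let $c(t)$ be $\mu\nu$ times a cutoff equal to one for $\sigma\le\sigma_1/2$ and to zero for $\sigma\ge\sigma_1$. Let $e^{i\theta}v$ be the transplant of $-e^{i\theta}\p_r\cH c$. We have
\begin{equation}\label{dipole}
-\p_r\cH c=\int_0^\infty\frac r{4s^2}e^{-r^2/4s}c(t-s)\,ds,\qquad|c(t-s)|\le\mu+s^{\frac{1+\alpha}2}\mathbf 1_{s\le\sigma_1}.
\end{equation}
So $|\p_r\cH c|\le\mu/r+C\sigma_1^{\alpha/2}$. The transplanting correction tends to zero with $\sigma_1$. We fix $\sigma_1$ small enough that $|v|\le\mu/r+\frac1{100}$ on $M$. From now on, $\sigma$ is sufficiently small. By \eqref{flux} and \eqref{Hest},
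\begin{equation}\label{vexp}
v-\varrho^{-1}\nu\in\cS^\alpha,\qquad rv_r+v=-r\cH c'+O(r).
\end{equation}

Near the origin, we use the following solution of the heat equation:
\[
q=e^{i\theta}\sum_{n\ge0}\frac{r^{2n+1}}{4^n\,n!\,(n+1)!}\,\p_t^n\Big(\frac\nu\mu\Big).
\]
Cauchy's estimates on the complex disk of radius $\sigma/2$ about $\sigma$ give
\[
|\p_t^n(\nu/\mu)|\le Cn!\,(2/\sigma)^n/\mu.
\]
Thus the series converges and $q-\varrho e^{i\theta}\nu\in\cS^\alpha$. For $\varrho\le8$, we also have $|q|\le1.01\varrho$ and $\mu|q_r|+\sigma|q_t|\le C$.

Choose a cutoff $\beta(\varrho)$ equal to zero for $\varrho\le\frac12$ and to one for $\varrho\ge2$, and put
\[
p=(1-\beta)\,q/|q|^2+\beta\,e^{i\theta}v.
\]
The map $(p,0)$ solves \eqref{hm} for $h_0$ outside the \emph{band} $\frac14\le\varrho\le4$, since there it takes values in the two Euclidean regions. It differs from the model map by an element of $\cS^\alpha$. Therefore its error satisfies $r^2W\in\cS^\alpha$.

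Let $I(t)=\int E_1\,dr/r$ for this map, so that $I\in\cS^\alpha$. Since $|j|\le C/\sigma$ for $r\le4\mu$, \eqref{E12} gives $I=k^-(4\mu,t)+O(\sigma^\alpha)$. At $r=4\mu$ we have $k^-=\frac12(rv_r+v)\cdot(rv_r-v)$. By \eqref{vexp} and the bound $\mu\le\sigma^\alpha$,
\[
I=c(t)\cdot\cH c'(4\mu,t)+O(\sigma^\alpha).
\]
If $\sigma_1$ is small, then $-c(t)\cdot c'(t-s)\asymp\mu\,(\sigma+s)^{\frac{\alpha-1}2}$ for $\sigma+s\le\sigma_1/2$. The remaining values of $s$ contribute $O(\mu)$ to $I$. Since
\[
\mu\int_0^{\sigma_1/4}e^{-4\mu^2/s}(\sigma+s)^{\frac{\alpha-1}2}\,\frac{ds}s\asymp\sigma^\alpha\log(1/\sigma)
\]
for every $0<\alpha\le1$, we conclude that
\begin{equation}\label{Isize}
-I\asymp\sigma^\alpha\log(1/\sigma).
\end{equation}

\subsection{The circle component}
By \eqref{Isize}, we can choose a smooth $a(t)\ge0$, vanishing for $t\le-1$, such that $a=\sqrt{-2I}$ for small $\sigma$. Then $a\in\cS^{\alpha/2}$. Let $Y$ be the transplant of $\cH a$. By \eqref{Hest},
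\[
rY_r+a\in\cS^{3\alpha/2},\qquad\sigma Y_t\in\cS^{\alpha/2}.
\]
Integrating, we find a constant $Y_0$ with $Y-Y_0\in\cS^{\alpha/2}$. We define
\[
y=\beta(\varrho)(Y-Y_0),\qquad u=(p,y).
\]
With respect to $h_0$, the error $W$ of $u$ is supported in the band, and $r^2W\in\cS^{\alpha/2}$. Since $h_0$ is a product metric, $E_1$ and $E_2$ are sums of contributions from $p$ and from $y$. The latter are quadratic in $y$. Hence $E_1\in\cS^\alpha$ and $E_2\in\cS^{\alpha-1}$. By the choice of $a$, there is a cancellation:
\begin{equation}\label{balance}
\int E_1\,\frac{dr}r=I+\tfrac12(rY_r)^2\big|_{r=4\mu}-\int_0^{4\mu}r^2y_ry_t\,dr\ \in\ \cS^{2\alpha}.
\end{equation}

\subsection{The target metric}
Regard $u$ as a map of $(\varrho,\theta,\zeta)\in(\frac18,8)\times S^1\times(0,\zeta_0)$, and extend it to $-\zeta_0<\zeta\le0$ by the model map. The extension is smooth. For small $\zeta_0$ it is an embedding, since the model map is one. Call its image $\Sigma$. The band is mapped into $\{\frac15<|p|<5\}$, while points with $\varrho\notin(\frac18,8)$ are mapped outside $\{\frac16\le|p|\le6\}$. All changes of metric will be supported in this last set.

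We first remove the part of $W$ tangent to $\Sigma$. We seek corrections $\tilde k^\pm$ and $\tilde j$ to the coefficients in \eqref{kform}, supported in the band, such that
\begin{equation}\label{correct}
r\p_r\tilde j=\p_t\tilde k^+-E_2,\qquad r\p_r\tilde k^-=r^2\tilde j-E_1.
\end{equation}
Choose $\beta_0,\beta_1\in C_c^\infty(\frac14,4)$ with $\int\varrho^{2l}\beta_i\,d\varrho/\varrho=\delta_{il}$ for $i,l\in\{0,1\}$. Put $\tilde k^+=a_0(t)\beta_0(\varrho)+a_1(t)\beta_1(\varrho)$, where
\[
a_0'=\int E_2\,\frac{dr}r,\qquad(\mu^2a_1)'=\int(r^2E_2-2E_1)\,\frac{dr}r,
\]
and both equations are integrated from zero data at $t=0$. By \eqref{balance}, their right sides belong to $\cS^{\alpha-1}$ and $\cS^{2\alpha}$, respectively. Thus $a_0,a_1\in\cS^\alpha$.

Define $\tilde j$ and then $\tilde k^-$ by integrating \eqref{correct} from $r=0$. The equation for $a_0$ says that $\tilde j$ vanishes for $\varrho\ge4$. Integration by parts and the equation for $a_1$ give
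\[
\int r^2\tilde j\,\frac{dr}r=-\frac12\int r^2\big(\p_t\tilde k^+-E_2\big)\frac{dr}r=\int E_1\,\frac{dr}r,
\]
so $\tilde k^-$ vanishes there as well. Moreover, $\tilde k^\pm$ and $\sigma\tilde j$ belong to $\cS^\alpha$. We have
\[
\frac{dr}r=\frac{d\varrho}\varrho+\frac{1+\alpha}2\,\frac{d\zeta}{\zeta^2},\qquad dt=-\sigma\,\frac{d\zeta}{\zeta^2}.
\]
Hence the tensor
\[
\tilde k=(\tilde k^++\tilde k^-)\frac{dr^2}{r^2}+(\tilde k^+-\tilde k^-)\,d\theta^2+2\tilde j\,\frac{dr}r\,dt
\]
has coefficients in $\cS^\alpha$ in the coordinates $(\varrho,\theta,\zeta)$. Extended by zero, it is smooth on $\Sigma$.

Cut $\tilde k$ off at a small positive value of $\zeta$. Extend it to $N$ by pulling back under a tubular projection and cutting off in the normal directions. Adding the result to $h_0$ gives a smooth Riemannian metric $h_1$. By \eqref{E12} and \eqref{correct}, the new error $W_1=\tau_{h_1}(u)-u_t$ is $h_1$-orthogonal to $\Sigma$ for small $\sigma$. It is still supported in the band.

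Both $r^2W$ and $h_1-h_0$ vanish to infinite order at $\zeta=0$, and $r^2|\n u|^2$ is smooth and positive on $\Sigma$. So $W_1/|\n u|_{h_1}^2$, extended by zero to $\zeta\le0$, is a smooth normal vector field along $\Sigma$. Using an $h_1$-tubular neighborhood, choose $\psi\in C^\infty(N)$, supported in $\{\frac16<|p|<6\}$, with $\psi=0$ on $\Sigma$ and
\[
\mathrm{grad}_{h_1}\psi=W_1/|\n u|^2_{h_1}\qquad\text{on }\Sigma,\text{ for small }\zeta.
\]
Let $h=e^{2\psi}h_1$. Since $\psi\circ u=0$, the formula for a conformal change of the target metric gives
\[
\tau_h(u)=\tau_{h_1}(u)-|\n u|_{h_1}^2\,\mathrm{grad}_{h_1}\psi=u_t.
\]
Thus $u$ is a smooth solution of \eqref{hm} into $(N,h)$ on $M\times[-\sigma_2,0)$, for some $\sigma_2>0$.

\subsection{Completion of the proof}
For $4\mu\le r\le\frac12$, \eqref{dipole} and the bound $a\le C\sigma^{\alpha/4}$ give
\[
r|\n u|\le C\big(\mu/r+\sigma^{\alpha/4}+r^{\alpha/2}\big).
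\]
At the scale $\mu$, the map is asymptotic to the nonconstant model map. Hence, for every sufficiently small $\eps$ and then every sufficiently small $R$, we have $\lambda(t)\asymp\mu$.

The body map is $(e^{i\theta}v(r,0),\,Y(r,0)-Y_0)$. By \eqref{Isize}, we have $a(-s)\asymp s^{\alpha/2}\sqrt{\log(1/s)}$ for small $s$. Since $a\ge0$, retaining only the range $r^2\le s\le2r^2$ gives
\[
Y(0,0)-Y(r,0)=\int_0^\infty\big(1-e^{-r^2/4s}\big)a(-s)\,\frac{ds}{2s}+O(r^2)\ge C^{-1}r^\alpha\sqrt{\log(1/r)}.
\]
If $\alpha=1$, then \eqref{dipole} shows that $v(r,0)\to0$ as $r\to0$, and that the first component of $v(r,0)$ is at least
\[
C^{-1}r\int_{r^2}^{\sigma_1/2}\frac{ds}s-Cr\ge C^{-1}r\log(1/r)
\]
for small $r$, after enlarging $C$. This completes the proof of Theorem \ref{thm:sharp}.\qed

\end{document}
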